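\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Large data scattering for fourth-order Schr\"odinger equations]{Large Data Scattering for Defocusing Fourth-Order Schr\"odinger Equations in the Full Short-Range Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

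\begin{abstract}
We prove large data scattering for the defocusing fourth-order Schr\"odinger equation
\[
i\partial_tu+\Delta^2u-\mu\Delta u+|u|^pu=0\qquad\text{in }\R^d,\quad \mu\ge 0,
\]
in every dimension $d\geq 1$ and for every energy-subcritical power $p>\frac2d$. Each solution with $u_0\in H^2$ and $|x|^{2/3}u_0\in L^2$ converges to a free solution in $H^2$, with a polynomial rate in $L^2$. No smallness or symmetry is assumed. The range is sharp: for $p\le\frac2d$ no nonzero solution in this class scatters. Previous large data results required $p\geq\frac8d$. The equation has no pseudo-conformal law, and we replace it by a monotonicity formula built from a subsolution of the Hamilton--Jacobi equation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider the defocusing fourth-order Schr\"odinger equation on $\R^d$, $d\geq1$,
\begin{equation}\label{maineq}
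\begin{split}
&i\partial_tu+\Delta^2u-\mu\Delta u+|u|^pu=0,\\
&u(0,x)=u_0(x),
\end{split}
\end{equation}
where $\mu\ge0$. We always assume that $0<p<p^*$, with $p^*=\infty$ for $d\le4$ and $p^*=\frac8{d-4}$ for $d\ge5$. Equations of this type go back to the work of Karpman \cite{Karp} and Karpman and Shagalov \cite{KarpSh} on higher-order dispersion in nonlinear optics.

In this paper we determine the powers $p$ for which localized solutions of \eqref{maineq}, of arbitrary size, are asymptotically free. They are exactly the powers $p>\frac2d$.

\subsection{Prior Work}
The Cauchy problem in $H^2$ is well understood \cite{FIP,BKS,Pau,LZ}, and all solutions of \eqref{maineq} are global. When $\mu=0$, the scaling $u\mapsto \nu^{4/p}u(\nu^4t,\nu x)$ singles out the mass-critical power $p=\frac8d$ and the energy-critical power $p=p^*$.

The large data scattering theory has been developed for $p\ge\frac8d$. Pausader and Xia \cite{PX} treated $p>\frac8d$ in dimensions $d\le4$, and Pausader and Shao \cite{PS} treated $p=\frac8d$ in dimensions $d\ge5$. See \cite{Pau,Pau2,MXZ} for the cubic and energy-critical equations in high dimensions, and \cite{Dinh,IKN} for the focusing equation below the ground state.

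In the mass-subcritical regime $p<\frac8d$, the known results on the Cauchy problem concern small data. Let $\mu=0$. Free solutions decay like $t^{-d/4}$ in $L^\infty$, so that $\|u\|_{L^\infty}^p$ is expected to be integrable in time when $p>\frac4d$. This range was covered for $d=1$ by Hayashi, Mendez-Navarro and Naumkin \cite{HMN} (see also \cite{HKN}), and for $d=1,2$ by Aoki, Hayashi and Naumkin \cite{AHN}. The endpoint $d=1$, $p=4$ is studied in \cite{HN}. Wang \cite{Wang} reached part of the mass-subcritical regime for small radial data. Toprak and Xie \cite{TX}, whose paper is our starting point, used space-time resonances to prove small data scattering in $\R^5$ for the nonlinearities $\alpha u^2+\beta\bar u^2$.

The powers $\frac8d$ and $\frac4d$ both reflect the behavior of the solution in the region $|x|\les t^{1/4}$. Almost all the mass of a free wave lies instead in the region $|x|\approx t$, where its amplitude is $t^{-d/2}$. This suggests that the threshold for scattering is $p=\frac2d$, in agreement with the modified wave operators constructed by Segata \cite{Seg} for $d=1$, $p=2$. To our knowledge, scattering for arbitrary localized data was not known for any $p<\frac8d$. For $\mu=0$ and $\frac2d<p<\frac4d$ it was not known even for general small Schwartz data.

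\subsection{Method and main result}
We first recall the second-order theory. Solutions of $i\psi_t=-\frac12\Delta\psi+|\psi|^p\psi$ obey the pseudo-conformal law of Ginibre and Velo \cite{GV}, which controls
\begin{equation}\label{pc}
\frac1{2t}\|(x+it\nabla)\psi\|_2^2+\frac{2t}{p+2}\|\psi\|_{p+2}^{p+2}
=tE(\psi)-\im\int\bar\psi\,x\cdot\nabla\psi+\int\frac{|x|^2}{2t}|\psi|^2 .
\end{equation}
Here $E$ is the energy. From this law Tsutsumi and Yajima \cite{TY} deduced scattering in $L^2$ for $p>\frac2d$. Burq, Georgiev, Tzvetkov and Visciglia \cite{BGTV} improved the convergence to $H^1$. For $p\le\frac2d$ there is no scattering, by Strauss \cite{Str} and Barab \cite{Bar}.

The left side of \eqref{pc} has no useful counterpart for \eqref{maineq}. The operator replacing $x+it\nabla$ is of third order and does not act as a derivation on the nonlinearity. We generalize the right side instead. We keep the energy and the virial, and replace $|x|^2/2t$ by a weight $S(t,x)$ adapted to the dispersion relation $\omega$. Convexity of $\omega$ makes the resulting functional monotone, up to errors involving higher derivatives of $S$. We absorb these errors by taking for $S$ an explicit \emph{subsolution} of $\partial_tS+\omega(\nabla S)=0$. The argument uses no pointwise decay of $u$, which is why it passes below $p=\frac4d$.

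Define the space $X$ by its norm
\[
\|v\|_X=\|v\|_{H^2}+\|\la x\ra^{2/3}v\|_{L^2}.
\]

\begin{theorem}\label{th:main}
Let $d\ge1$, $\mu\ge0$ and $\frac2d<p<p^*$. For every $u_0\in X$ there exist $u_\pm\in H^2(\R^d)$ such that the solution of \eqref{maineq} satisfies
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\big\|u(t)-e^{it(\Delta^2-\mu\Delta)}u_\pm\big\|_{H^2}=0 .
\end{equation}
Moreover, there is $\delta_0=\delta_0(d,\mu)>0$ such that, with $\delta=\min(\delta_0,\frac{dp}2-1)$ and for $\pm t\ge1$,
\begin{equation}\label{rates}
\big\|u(t)-e^{it(\Delta^2-\mu\Delta)}u_\pm\big\|_{L^2}\le C|t|^{-\delta/2},
\qquad \|u(t)\|_{L^{p+2}}^{p+2}\le C|t|^{-1-\delta}.
\end{equation}
The constant $C$ depends only on $d,\mu,p$ and $\|u_0\|_X$.
\end{theorem}

The lower bound on $p$ cannot be improved.

\begin{theorem}\label{th:sharp}
Let $d\geq 1$, $\mu\geq 0$, $0<p\le\frac2d$ and $u_0\in X\setminus\{0\}$. Then $\|u(t)\|_{L^{p+2}}^{p+2}\le C|t|^{-dp/2}$ for $|t|\ge1$, but $e^{-it(\Delta^2-\mu\Delta)}u(t)$ has no limit in $L^2$ as $t\to+\infty$ or as $t\to-\infty$.
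\end{theorem}

\begin{remark}
The quadratic nonlinearity $|u|u$ is covered by Theorem~\ref{th:main} for $3\le d\le11$, and the cubic one for $2\le d\le7$. Gauge invariance and the defocusing sign are essential to the proof, so the nonlinearities of \cite{TX} are not included.
\end{remark}

\begin{remark}
By Lemma~\ref{lem:weight}, half of the mass stays in a ball of radius $O(|t|)$. H\"older's inequality then gives $\|u(t)\|_{p+2}^{p+2}\gtrsim|t|^{-dp/2}$ for $u_0\ne0$. Our decay rate is therefore optimal for all $p\le\frac2d(1+\delta_0)$.
\end{remark}

\begin{remark}
Let $d=1$, $\mu=0$ and $2<p\le3$. A free solution with Schwartz data of nonzero mean has size $t^{-1/4}$ for $|x|\ll t^{1/4}$. The $(p+2)$-th power of its $L^{p+2}$ norm is thus at least $ct^{-(p+1)/4}\ge ct^{-1}$. By \eqref{rates}, the nonlinear solution with the same data decays strictly faster, however small the data are.
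\end{remark}

The main ingredient of the proof is the monotonicity formula of Sections~\ref{sec:disp} and~\ref{sec:Phi}. The idea of measuring the difference between $x/t$ and the group velocity by a monotone quantity is familiar from propagation estimates in linear scattering theory \cite{Graf,DG}. For virial identities for fourth-order equations, see \cite{BL}. In Sections~\ref{sec:W} and~\ref{sec:proof} we adapt three second-order arguments: testing the rescaled solution against itself at an earlier time \cite{TY}, controlling a moment outside a cone \cite{BGTV}, and the obstruction of \cite{Str,Bar}.

\subsection{Organization of the paper}
Section~\ref{sec:setup} introduces the functional and outlines the proof. Section~\ref{sec:technical} contains the Cauchy theory and the virial identities. In Section~\ref{sec:disp} we construct $S$ and prove the coercivity estimates. Section~\ref{sec:Phi} proves the decay of the functional, and Section~\ref{sec:W} derives bounds on the rescaled solution. Both theorems are proved in Section~\ref{sec:proof}.

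\subsection{Notations}
\begin{itemize}
\item $A\les B$ means $A\le CB$ with $C=C(d,\mu,p)$, and $A\approx B$ means $A\les B\les A$. We write $\les_u$ if $C$ also depends on $\|u(0)\|_X$.
\item $\|\cdot\|_r$ is the norm of $L^r(\R^d)$, $\la x\ra=(1+|x|^2)^{1/2}$, and $(v,h)=\re\int v\bar h\,dx$.
\item $\chi\in C_c^\infty(\R^d;[0,1])$ equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$.
\item $F(v)=|v|^pv$, $j(v)=\im(\bar v\nabla v)$, and $h_{[t]}(x)=t^{-d/2}h(x/t)$.
\item For a real vector field $\zeta$ we set $B_\zeta=-i(\zeta\cdot\nabla+\frac12\dv\zeta)$. This operator is symmetric, and $(B_\zeta v,v)=\int\zeta\cdot j(v)$.
\end{itemize}

\section{Set-up and Outline of the proof}\label{sec:setup}

Replacing $u(t,x)$ by $\bar u(t,\sqrt2x)$ turns \eqref{maineq} into the case $\lambda=1$ of
\begin{equation}\label{eq}
i\partial_tu=Hu+\lambda F(u),\qquad H=\omega(-i\nabla),\qquad\omega(\xi)=\tfrac14|\xi|^4+\tfrac\mu2|\xi|^2 .
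\end{equation}
We also need the free equation, so we allow $\lambda\in\{0,1\}$. From now on, a \emph{solution} is a function $u\in C(\R;H^2)$ that solves \eqref{eq} and has $u(0)\in X$. By time reversal it is enough to study $t\to+\infty$. Put
\[
T(v)=\tfrac14\|\Delta v\|_2^2+\tfrac\mu2\|\nabla v\|_2^2,\qquad
P(v)=\tfrac2{p+2}\|v\|_{p+2}^{p+2},\qquad
A(v)=\int x\cdot j(v).
\]
The conserved energy is $E=T(u)+\lambda P(u)$.

\subsection{Set-up for the monotonicity formula}
Given a real function $S(t,x)$, let $k=\nabla S$ and define
\begin{align}
\cK_t(v)&=T(v)-\frac1tA(v)+\frac1t\int S|v|^2,\label{defK}\\
\cD_t(v)&=\frac34\|\Delta v\|_2^2+\frac\mu2\|\nabla v\|_2^2-\big(B_kv,(\mu-\Delta)v\big)-\int\partial_tS\,|v|^2.\label{defD}
\end{align}
Our substitute for \eqref{pc} is
\begin{equation}\label{defPhi}
\Phi(t)=tE-A(u)+\int S|u|^2=t\big(\cK_t(u)+\lambda P(u)\big).
\end{equation}
The identities of Section~\ref{sec:technical} give
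\begin{equation}\label{dPhi}
\Phi'(t)=-\cD_t(u)-\lambda\Big(\frac{dp}2-1\Big)P(u).
\end{equation}
The nonlinear term has a favorable sign precisely when $p\ge\frac2d$, whatever $S$ is. We are left with the linear problem of choosing $S$ so that $\cD_t$ dominates $|\cK_t|$.

The natural candidate is $S=tL(x/t)$, where $L$ is the Legendre transform of $\omega$. The symbol of $\cK_t$ is then $\omega(\xi)-\frac xt\cdot\xi+L(\frac xt)$. It is nonnegative and vanishes exactly when $x=t\nabla\omega(\xi)$, and the same holds for the principal symbol of $\cD_t$. Passing from symbols to quadratic forms, however, produces a potential of size
\begin{equation}\label{defgamma}
\gamma=|\nabla k|^2+|k||\nabla^2k| .
\end{equation}
For $\mu=0$ we have $L(y)=\frac34|y|^{4/3}$ and $\gamma\approx t^{-2/3}|x|^{-4/3}$. This is singular at the origin, and it is as large as the main terms when $|x|\approx t^{1/4}$. We therefore modify $S$, and measure the modification by
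\begin{equation}\label{defects}
\rho=-\partial_tS-\omega(k),\qquad
\beta=\nabla\omega(k)-\frac xt,\qquad
V=\omega(k)-\frac{x\cdot k-S}t .
\end{equation}
All three vanish for $S=tL(x/t)$. We will arrange that $\rho$ dominates $\gamma$, while $\rho$, $\beta$ and $V$ remain under control.

\subsection{Decomposition of $u$}
For $t\geq 1$ we write
\begin{equation}\label{decomp}
u(t)=e^{iS(t)}w(t),\qquad w(t,x)=t^{-d/2}\,W(t,x/t).
\end{equation}
We use the weights
\begin{equation}\label{weights}
\begin{aligned}
\kappa&=\big(t^{-3/2}+|x/t|^2\big)^{1/6},& m&=t^{-3/2}\kappa^{-2}&&\text{if }\mu=0,\\
\kappa&=\big(1+|x/t|^2\big)^{1/6},& m&=t^{-2}&&\text{if }\mu>0,
\end{aligned}
\end{equation}
and the quantities
\[
N_t(w)=\int|\Delta w|^2+\kappa^2|\nabla w|^2+m|w|^2\,dx,\qquad
\cN(t)=N_t(w(t))+\lambda P(u(t)).
\]
In both cases $m\le t^{-1}$ for $t\ge1$. Also, $\kappa(t,ty)$ and $m(t,ty)$ are nonincreasing in $t$ for fixed $y$. Hence
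\begin{equation}\label{dil}
N_t(h_{[t]})\le N_s(h_{[s]}),\qquad P(h_{[t]})\le P(h_{[s]})\qquad\text{for }1\le s\le t.
\end{equation}

For $p>\frac2d$ we will show that
\[
0\le\Phi(s)\le s^{-\delta}\Phi(1),\qquad
\int_s^\infty\cN(t)\,dt\les\Phi(s),\qquad
\sup_{s\le t\le4s}\|W(t)-W(s)\|_2^2\les s\,\cN(s).
\]
The last bound also applies to the free solution that equals $u(s)$ at time $s$. Thus $u$ is close to a free solution on each dyadic time interval, with summable errors.

\section{The Cauchy Problem and Virial Identities}\label{sec:technical}

\subsection{The Cauchy problem}
We use two known results. Let $r=p+2$ and $q=\frac{8(p+2)}{dp}$. Since $p<p^*$, we have $H^2\subset L^r$ and $q>2$.

First, each $u_0\in H^2$ generates a unique $u\in C(\R;H^2)\cap C^1(\R;H^{-2})$ solving \eqref{eq}, and both $\|u\|_2$ and $E$ are conserved \cite{Pau,LZ}. In particular, $u$ is bounded in $H^2$.

Second, if $I$ is an interval with $|I|\le1$ and $t_0\in I$, the Strichartz estimate
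\begin{equation}\label{strich}
\|v\|_{L^\infty(I;L^2)}+\|v\|_{L^q(I;L^r)}\les\|v(t_0)\|_2+\|(i\partial_t-H)v\|_{L^{q'}(I;L^{r'})}
\end{equation}
holds \cite{BKS,Pau}.

\begin{lemma}\label{lem:reg}
Every solution satisfies $\nabla u\in L^q_{\rm loc}(\R;L^r)$.
\end{lemma}

\begin{proof}
Apply \eqref{strich} to $v(t,x)=u(t,x+y)-u(t,x)$. The last term is at most
\[
C|I|^{1-2/q}\|u\|^p_{L^\infty L^r}\|v\|_{L^q(I;L^r)},
\]
and is absorbed on intervals whose length is independent of $y$. Iterating, we get $\|v\|_{L^q(I;L^r)}\le C_{I,u}\|v(0)\|_2\le C_{I,u}|y|\,\|\nabla u(0)\|_2$ on every bounded interval $I$. Divide by $|y|$ and let $y\to0$.
\end{proof}

\subsection{Virial identities}
The identities below are understood in time-integrated form.

\begin{definition}
A smooth real function $\phi$ on $[1,\infty)\times\R^d$ is admissible if, locally uniformly in $t$,
\[
|\phi|+|\partial_t\phi|\le C\la x\ra^{4/3},\qquad|\nabla\phi|\le C\la x\ra^{1/3},\qquad|\nabla^2\phi|\le C.
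\]
\end{definition}

\begin{lemma}\label{lem:weight}
We have $\|\la x\ra^{1/3}\nabla v\|_2\les\|v\|_X$. Every solution satisfies $\|u(t)\|_X\les_u\la t\ra^{2/3}$, and for admissible $\phi$,
\begin{equation}\label{massid}
\frac d{dt}\int\phi|u|^2=\int\partial_t\phi\,|u|^2+\big(B_{\nabla\phi}u,(\mu-\Delta)u\big).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\phi$ and its derivatives are bounded. Since $(F(u),i\phi u)=0$, the left side of \eqref{massid} equals $\int\partial_t\phi|u|^2+2(Hu,i\phi u)$. Using $\Delta(\phi u)=\phi\Delta u+2iB_{\nabla\phi}u$, we find
\[
2(Hu,i\phi u)=\tfrac12\big(\Delta u,i\Delta(\phi u)\big)+\mu\big(\nabla u,i\nabla(\phi u)\big)
=-(\Delta u,B_{\nabla\phi}u)+\mu(B_{\nabla\phi}u,u).
\]
This proves \eqref{massid} for such $\phi$, on any time interval.

Let $\phi_n=\la x\ra^{2/3}(1+\la x\ra^{2/3}/n)^{-1}$. Uniformly in $n$ we have $|\nabla\phi_n|\les1$, $|\nabla(\phi_n^2)|\les\phi_n^{1/2}$ and $|\Delta(\phi_n^2)|\les1$. Integration by parts gives
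\begin{equation}\label{interp}
\int\phi_n|\nabla v|^2\le\|\phi_nv\|_2\|\Delta v\|_2+C\|v\|_2\|\nabla v\|_2 ,
\end{equation}
and the first claim follows as $n\to\infty$. By \eqref{massid} with $\phi=\phi_n^2$ and by \eqref{interp}, the function $y_n=\|\phi_nu\|_2^2$ satisfies $|y_n'|\les_u1+y_n^{1/4}$. Hence $y_n\les_u\la t\ra^{4/3}$, which gives the second claim.

Finally, if $\phi$ is admissible, then $\chi(x/n)\phi$ is admissible uniformly in $n$. We obtain \eqref{massid} by dominated convergence.
\end{proof}

It follows that $A$ is a bounded quadratic form on $X$, and that multiplication by $e^{\pm i\phi(t)}$ is bounded on $X$ for admissible $\phi$. Note also that $C_c^\infty$ is dense in $X$.

\begin{lemma}\label{lem:virial}
Every solution satisfies
\begin{equation}\label{virial}
\frac d{dt}A(u)=\|\Delta u\|_2^2+\mu\|\nabla u\|_2^2+\lambda\frac{dp}2P(u).
\end{equation}
\end{lemma}

\begin{proof}
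Let $\zeta=\chi(x/n)x$ and $\Gamma=iB_\zeta=\zeta\cdot\nabla+\frac12\dv\zeta$. Let the superscript $\epsilon$ denote mollification in $x$. As $\Gamma$ is antisymmetric,
\begin{align*}
\frac d{dt}(B_\zeta u^\epsilon,u^\epsilon)&=2\big(Hu^\epsilon+\lambda F(u)^\epsilon,\Gamma u^\epsilon\big)\\
&=\tfrac12\big(\Delta u^\epsilon,[\Delta,\Gamma]u^\epsilon\big)+\mu\big(\nabla u^\epsilon,[\nabla,\Gamma]u^\epsilon\big)+2\lambda\big(F(u)^\epsilon,\Gamma u^\epsilon\big).
\end{align*}
Integrate in time and let $\epsilon\to0$. The commutators have order at most two, so the linear terms converge. The last term converges by Lemma~\ref{lem:reg}, since $F(u)\in L^\infty L^{r'}$. For almost every $t$,
\[
2(F(u),\Gamma u)=\int\frac2{p+2}\,\zeta\cdot\nabla|u|^{p+2}+\dv\zeta\,|u|^{p+2}\,dx=\frac p{p+2}\int\dv\zeta\,|u|^{p+2}.
\]
Now let $n\to\infty$. The derivatives of $\zeta$ of positive order are bounded uniformly in $n$, and $\zeta=x$ for $|x|\le n$. Since $[\Delta,x\cdot\nabla]=2\Delta$ and $[\nabla,x\cdot\nabla]=\nabla$, dominated convergence gives \eqref{virial}.
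\end{proof}

By \eqref{massid} and \eqref{virial}, for every admissible $S$ the function $\Phi$ is locally Lipschitz on $[1,\infty)$ and satisfies \eqref{dPhi}.

\section{The Phase and the Quadratic Forms}\label{sec:disp}

In this section $t\ge1$, and no constant depends on $p$.

\subsection{Construction of the phase}
Recall the quantities $\gamma,\rho,\beta,V$ from \eqref{defgamma} and \eqref{defects}.

\begin{lemma}\label{lem:phase}
Let $C_0\ge1$. There is an admissible $S$ such that
\begin{gather}
\rho\ge C_0\gamma,\label{ph1}\\
|k|^2+\mu\les\kappa^2\les|k|^2+1,\qquad\rho+|V|\les m,\qquad|\beta|\les\kappa\, m^{1/2},\label{ph2}
\end{gather}
and, for all $w\in X$,
\begin{equation}\label{ph3}
N_t(w)\les\int|\Delta w|^2+(|k|^2+\mu)|\nabla w|^2+\rho|w|^2\,dx.
\end{equation}
The implicit constants may depend on $C_0$.
\end{lemma}

\begin{proof}
Let $R\geq 1$ be a large constant.

\emph{The case $\mu>0$.} The map $\nabla\omega(\xi)=(|\xi|^2+\mu)\xi$ is a diffeomorphism of $\R^d$, and $\nabla^2\omega(\xi)\ge(|\xi|^2+\mu)\mathrm{Id}$. Its inverse $\xi_*(y)$ therefore satisfies
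\[
\la\xi_*\ra\approx\la y\ra^{1/3},\qquad|\nabla\xi_*|\les\la\xi_*\ra^{-2},\qquad|\nabla^2\xi_*|\les\la\xi_*\ra^{-5}.
\]
Let $L(y)=y\cdot\xi_*-\omega(\xi_*)$, so that $\nabla L=\xi_*$, and set
\[
S(t,x)=tL(x/t)+R/t .
\]
Then $S$ is admissible, $k=\xi_*(x/t)$, $\beta=0$ and $\rho=V=Rt^{-2}$. Moreover $\gamma\le Ct^{-2}$ with $C$ independent of $R$. All the claims follow once $R$ is large.

\emph{The case $\mu=0$.} We set
\begin{equation}\label{sigma}
S(t,x)=R\,\sigma(z),\qquad\sigma(z)=\frac34\la z\ra^{4/3}+\frac32\la z\ra^{-2/3},\qquad z=\frac x\ell,\quad\ell=R^{3/4}t^{1/4}.
\end{equation}
Let $\theta=|z|^8\la z\ra^{-8}$. Direct computation gives
\begin{gather*}
\nabla\sigma=|z|^2z\la z\ra^{-8/3},\qquad|\nabla\sigma|^2\nabla\sigma=\theta z,\qquad\la z\ra^{-2}\le1-\theta\le4\la z\ra^{-2},\\
\sigma-\tfrac34z\cdot\nabla\sigma=3\la z\ra^{-2/3}-\tfrac34\la z\ra^{-8/3},\qquad
|\nabla^n\sigma|\les|z|^{4-n}\la z\ra^{-8/3}\quad(n=1,2,3).
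\end{gather*}
In particular $S$ is admissible. With $\tau=t/R$ we have
\[
k=\tau^{-1/4}\nabla\sigma,\qquad\frac xt=\tau^{-3/4}z,\qquad
\partial_tS=-\frac{z\cdot\nabla\sigma}{4\tau},\qquad\omega(k)=\frac{\theta\,z\cdot\nabla\sigma}{4\tau}.
\]
Consequently,
\begin{equation}\label{explicit}
\rho=\frac{1-\theta}{4\tau}\,|z|^4\la z\ra^{-8/3},\qquad
\beta=-\tau^{-3/4}(1-\theta)z,\qquad
V=\frac{\sigma-\frac34z\cdot\nabla\sigma}\tau-\rho .
\end{equation}
Each $x$-derivative brings a factor $\ell^{-1}=R^{-1}\tau^{-1/4}$. Hence, with $C$ independent of $R$,
\[
\gamma\le\frac C{R^2\tau}|z|^4\la z\ra^{-16/3},\qquad\text{whereas}\qquad\rho\ge\frac1{4\tau}|z|^4\la z\ra^{-14/3}.
\]
We fix $R$ so large that \eqref{ph1} holds. Then
\[
\kappa\approx t^{-1/4}\la z\ra^{1/3},\qquad m\approx t^{-1}\la z\ra^{-2/3},\qquad\kappa\, m^{1/2}=t^{-3/4},
\]
and \eqref{ph2} follows from \eqref{explicit} and the formula for $k$.

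It remains to prove \eqref{ph3}. For $|x|\ge\ell$ we have $|k|\approx\kappa$ and $\rho\approx m$, so this region is controlled. For $|x|\le2\ell$ we have $\kappa\approx\ell^{-1}$ and $m\approx\ell^{-4}$. The function $v=\chi(x/\ell)w$ satisfies Poincar\'e's inequality $\|v\|_2\les\ell\|\nabla v\|_2$, as well as $\|\nabla v\|_2^2\le\|v\|_2\|\Delta v\|_2$. Therefore
\[
\ell^{-4}\|v\|_2^2+\ell^{-2}\|\nabla v\|_2^2\les\|\Delta v\|_2^2
\les\|\Delta w\|_2^2+\int_{\ell\le|x|\le2\ell}|k|^2|\nabla w|^2+\rho|w|^2\,dx .
\]
This controls the region $|x|\le\ell$.
\end{proof}

\subsection{Coercivity}
For $w\in C_c^\infty$ and any smooth $S$, put
\[
a=-\Delta w,\qquad b=B_kw,\qquad c=|k|^2w,\qquad I=\int|k|^2|\nabla w|^2 .
\]
If $v=e^{iS}w$, then
\begin{equation}\label{conj}
-e^{-iS}\Delta v=a+2b+c,\qquad e^{-iS}B_kv=b+c .
\end{equation}
Integration by parts gives
\begin{align*}
(a,c)&=I-\frac12\int\Delta(|k|^2)\,|w|^2,\\
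\|b\|_2^2&=\|k\cdot\nabla w\|_2^2-\int\Big(\frac14(\dv k)^2+\frac12k\cdot\nabla\dv k\Big)|w|^2 .
\end{align*}
In both lines the coefficient of $|w|^2$ is bounded in absolute value by $C_0\gamma$, where $C_0\ge1$ depends only on $d$. \emph{From now on $S$ is the phase given by Lemma~\ref{lem:phase} for this $C_0$.} By \eqref{ph1},
\begin{equation}\label{abc}
|(a,c)-I|\le J,\qquad\|b\|_2^2\le I+J,\qquad\text{where }J=\int\rho|w|^2 .
\end{equation}

Besides \eqref{defK} and \eqref{defD} we need a third form, which will generate the evolution of $W$:
\[
\cG_t(w)=T(e^{iS}w)-\frac1tA(w)+\int\partial_tS\,|w|^2 .
\]

\begin{lemma}\label{lem:forms}
Let $w\in X$ and $v=e^{iS(t)}w$. Then
\begin{gather}
\cD_t(v)\gtrsim N_t(w),\label{f1}\\
|\cK_t(v)|+|\cG_t(w)|+\big\|\Delta v+|k|^2v\big\|_2^2\les N_t(w),\label{f2}\\
N_t(w)\le C\,\cK_t(v)+C't^{-1}\|v\|_2^2 ,\label{f3}
\end{gather}
with positive constants $C,C'$ depending only on $d$ and $\mu$.
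\end{lemma}

\begin{proof}
All terms are continuous on $X$, so we may take $w\in C_c^\infty$. Insert $-\partial_tS=\frac14|k|^4+\frac\mu2|k|^2+\rho$ in \eqref{defD}. The terms with a factor $\mu$ add up to $\frac\mu2\|(\nabla-ik)v\|_2^2=\frac\mu2\|\nabla w\|_2^2$. By \eqref{conj},
\begin{align*}
\cD_t(v)&=\tfrac34\|a+2b+c\|_2^2-(a+2b+c,b+c)+\tfrac14\|c\|_2^2+\tfrac\mu2\|\nabla w\|_2^2+J\\
&=\tfrac34\|a\|_2^2+2(a,b)+\|b\|_2^2+\tfrac12(a,c)+\tfrac\mu2\|\nabla w\|_2^2+J .
\end{align*}
We use $2|(a,b)|\le\frac57\|a\|_2^2+\frac75\|b\|_2^2$, and then \eqref{abc}:
\begin{align*}
\cD_t(v)&\ge\tfrac1{28}\|a\|_2^2-\tfrac25(I+J)+\tfrac12(I-J)+\tfrac\mu2\|\nabla w\|_2^2+J\\
&=\tfrac1{28}\|a\|_2^2+\tfrac1{10}(I+J)+\tfrac\mu2\|\nabla w\|_2^2 .
\end{align*}
Together with \eqref{ph3}, this proves \eqref{f1}.

Next, let
\[
Q=\tfrac14\|a+2b\|_2^2+\tfrac12(a,c)+\tfrac\mu2\|\nabla w\|_2^2 .
\]
Since $(b,c)+\mu(b,w)=\int\nabla\omega(k)\cdot j(w)$ and $j(v)=j(w)+k|w|^2$, we have
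\[
T(v)=Q+\int\nabla\omega(k)\cdot j(w)+\int\omega(k)|w|^2,\qquad A(v)=A(w)+\int x\cdot k\,|w|^2 .
\]
Therefore
\[
\cK_t(v)=Q+\int\beta\cdot j(w)+\int V|w|^2,\qquad\cG_t(w)=Q+\int\beta\cdot j(w)-J .
\]
By \eqref{abc} and \eqref{ph2} we have $\|a+2b\|_2^2+|Q|\les N_t(w)$, and also
\begin{equation}\label{lower}
\Big|\int\beta\cdot j(w)\Big|\les\|\kappa\nabla w\|_2\|m^{1/2}w\|_2,\qquad J+\int|V||w|^2\les\|m^{1/2}w\|_2^2 .
\end{equation}
Since $\|\Delta v+|k|^2v\|_2=\|a+2b\|_2$, this proves \eqref{f2}.

Finally, $|(a,b)|\le\frac15\|a\|_2^2+\frac54\|b\|_2^2$ and \eqref{abc} give
\[
Q+J\ge\tfrac1{20}\|a\|_2^2+\tfrac14(I+J)+\tfrac\mu2\|\nabla w\|_2^2\gtrsim N_t(w).
\]
Now \eqref{f3} follows from \eqref{lower}, Young's inequality and $m\le t^{-1}$.
\end{proof}

By \eqref{f1} and \eqref{f2} there is $\delta_0=\delta_0(d,\mu)>0$ such that
\begin{equation}\label{delta0}
\cD_t(v)\ge\delta_0|\cK_t(v)|\qquad\text{for all }v\in X,\ t\ge1 .
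\end{equation}
This is the constant in Theorem~\ref{th:main}.

\section{Estimates on $\Phi$}\label{sec:Phi}

We first use the free flow to show that $\cK_t$ is nonnegative.

\begin{lemma}\label{lem:pos}
For all $s\ge1$ and $v\in X$ we have $\cK_s(v)\ge0$.
\end{lemma}

\begin{proof}
Let $\lambda=0$ and $u(t)=e^{-i(t-s)H}v$, which lies in $X$ for all $t$ by Lemma~\ref{lem:weight}. By \eqref{dPhi} and \eqref{delta0}, the function $\Phi(t)=t\cK_t(u(t))$ satisfies $\Phi'\le-\delta_0|\Phi|/t$. If $\Phi(s)<0$, then $\Phi(t)\le(t/s)^{\delta_0}\Phi(s)\to-\infty$. This is impossible, because \eqref{f3} gives $\Phi(t)\ge-(C'/C)\|v\|_2^2$.
\end{proof}

From now on we put
\[
\delta=\delta_0\quad\text{if }\lambda=0,\qquad\qquad\delta=\min\Big(\delta_0,\frac{dp}2-1\Big)\quad\text{if }\lambda=1 .
\]
Thus $\delta>0$ exactly when $\lambda=0$ or $p>\frac2d$.

\begin{lemma}\label{lem:mono}
Every solution satisfies
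\begin{equation}\label{decay}
\cK_t(u(t))+\lambda P(u(t))\le t^{-1-\delta}\Phi(1)\les_ut^{-1-\delta},\qquad t\ge1 .
\end{equation}
If $\delta>0$, then in addition
\begin{equation}\label{integrated}
\int_s^\infty\cN(t)\,dt\les\Phi(s)\les s\,\cN(s),\qquad s\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Both $\cK_t(u)$ and $P(u)$ are nonnegative. Hence \eqref{dPhi} and \eqref{delta0} give $\Phi'\le-\delta\Phi/t$, whatever the sign of $\delta$. Moreover $\Phi(1)\les_u1$ by Lemma~\ref{lem:weight}. This proves \eqref{decay}.

If $\delta>0$, then \eqref{dPhi} and \eqref{f1} give $-\Phi'\gtrsim\cN$. We integrate and use $\Phi\ge0$ to obtain the first inequality in \eqref{integrated}. The second follows from \eqref{f2}.
\end{proof}

\begin{corollary}\label{cor:times}
If $\delta>0$, there are times $s_n\in[2^n,2^{n+1}]$, $n\ge0$, with $s_n\cN(s_n)\les_u2^{-n\delta}$.
\end{corollary}

\begin{proof}
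By Lemma~\ref{lem:mono}, the integral of $\cN$ over $[2^n,2^{n+1}]$ is $\les\Phi(2^n)\les_u2^{-n\delta}$. Choose a point $s_n$ at which $\cN$ does not exceed its mean over this interval.
\end{proof}

\section{Estimates on $W$}\label{sec:W}

Let $\cG_t(\cdot,\cdot)$ be the symmetric real-bilinear form associated with $\cG_t$. Polarizing \eqref{f2} gives
\begin{equation}\label{polar}
|\cG_t(w_1,w_2)|\les N_t(w_1)^{1/2}N_t(w_2)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:Weq}
For every solution and every $h\in C_c^\infty(\R^d)$,
\begin{equation}\label{Weq}
\frac d{dt}(W(t),h)=\cG_t(w,ih_{[t]})+\lambda\big(F(w),ih_{[t]}\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $(W,h)=(u,e^{iS}h_{[t]})$ and $\partial_th_{[t]}=-t^{-1}B_x(ih_{[t]})$. By \eqref{eq}, the left side of \eqref{Weq} equals
\[
\big(Hu,e^{iS}ih_{[t]}\big)+\big(w,\partial_tS\,ih_{[t]}\big)-\frac1t\big(w,B_x(ih_{[t]})\big)+\lambda\big(F(w),ih_{[t]}\big).
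\]
The first three terms add up to $\cG_t(w,ih_{[t]})$.
\end{proof}

\begin{lemma}\label{lem:osc}
If $\delta>0$, every solution satisfies
\[
\|W(t)-W(s)\|_2^2\les s\,\cN(s)\qquad\text{for }1\le s\le t\le4s .
\]
Consequently $W(t)$ converges in $L^2$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We integrate \eqref{Weq}, using \eqref{polar} and the bound $|(F(w),ih_{[t]})|\les P(w)+P(h_{[t]})$. By \eqref{dil},
\[
|(W(t)-W(s),h)|\les\int_s^t\cN(t')\,dt'+(t-s)\big(N_s(h_{[s]})+\lambda P(h_{[s]})\big).
\]
By density this holds for all $h\in X$. Take $h=W(s)$, so that $h_{[s]}=w(s)$. The right side is then $\les s\,\cN(s)$ by \eqref{integrated}. By conservation of mass, the left side equals $\frac12\|W(t)-W(s)\|_2^2$.

Now take $s=s_n$ from Corollary~\ref{cor:times}. Since $[2^{n+1},2^{n+2}]\subset[s_n,4s_n]$, the oscillation of $W$ in $L^2$ over $[2^{n+1},2^{n+2}]$ is $\les_u2^{-n\delta/2}$. This is summable.
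\end{proof}

The next lemma prevents energy from escaping to infinite velocity.

\begin{lemma}\label{lem:tight}
If $\delta>0$, every solution satisfies
\[
\lim_{\Lambda\to\infty}\ \limsup_{t\to\infty}\int_{|x|\ge\Lambda t}|k|^4|u|^2\,dx=0 .
\]
\end{lemma}

\begin{proof}
For $\Lambda\ge1$ let $\phi=\big(1-\chi(\frac x{\Lambda t})\big)|x/t|^{4/3}$. This weight is admissible, and $|k|^4\les\phi$ for $|x|\ge2\Lambda t$. Uniformly in $\Lambda$,
\[
\partial_t\phi=-\frac xt\cdot\nabla\phi,\qquad|\nabla\phi|\les\frac\kappa t,\qquad|\Delta\phi|\les\frac1{t^2}.
\]
We have $B_{\nabla\phi}u=e^{iS}B_{\nabla\phi}w+(k\cdot\nabla\phi)u$. Hence \eqref{massid} can be written as
\[
\frac d{dt}\int\phi|u|^2=\int\beta\cdot\nabla\phi\,|u|^2-\big((k\cdot\nabla\phi)u,\Delta u+|k|^2u\big)+\big(e^{iS}B_{\nabla\phi}w,(\mu-\Delta)u\big).
\]
By \eqref{ph2}, \eqref{f2} and the uniform $H^2$ bound,
\[
\|\kappa^2u\|_2\les\|u\|_{H^2}+\big\|\Delta u+|k|^2u\big\|_2\les_u1+\cN^{1/2}.
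\]
The first two terms in the identity are $\les t^{-1}\cN^{1/2}\|\kappa^2u\|_2$, again by \eqref{ph2} and \eqref{f2}. The third is $\les_ut^{-1}\cN^{1/2}+t^{-2}$. Their sum is therefore $\les_u\cN+t^{-2}$. For every $s\ge1$ we obtain
\[
\sup_{t\ge s}\int\phi|u|^2\le\int_{|x|\ge\Lambda s}|x/s|^{4/3}|u(s)|^2\,dx+C_u\int_s^\infty\big(\cN(t)+t^{-2}\big)\,dt ,
\]
with $C_u$ independent of $\Lambda$ and $s$. Let $\Lambda\to\infty$, using $u(s)\in X$. Then let $s\to\infty$, using \eqref{integrated}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Let $u$ be a solution of \eqref{eq} with $\lambda=1$, and let $f(t)=e^{itH}u(t)$ be its profile. The $L^{p+2}$ bounds in both theorems follow from \eqref{decay} and Lemma~\ref{lem:pos}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{Convergence in $L^2$.} Fix $s\ge1$ and let $\tilde u(t)=e^{-i(t-s)H}u(s)$. Let $\widetilde W$ and $\widetilde\cN$ be the quantities associated with this free solution. Then $\widetilde W(s)=W(s)$ and $\widetilde\cN(s)\le\cN(s)$. The map $u(t)\mapsto W(t)$ in \eqref{decomp} is unitary, and it is the same for $\lambda=0$ and $\lambda=1$. Applying Lemma~\ref{lem:osc} to both $u$ and $\tilde u$, we find for $s\le t\le4s$
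\[
\|f(t)-f(s)\|_2=\|u(t)-\tilde u(t)\|_2=\|W(t)-\widetilde W(t)\|_2\les\big(s\,\cN(s)\big)^{1/2}.
\]
With $s=s_n$ from Corollary~\ref{cor:times}, the oscillation of $f$ in $L^2$ over $[2^{n+1},2^{n+2}]$ is $\les_u2^{-n\delta/2}$. Summing in $n$, we obtain $u_+\in L^2$ with
\[
\|f(t)-u_+\|_2\les_ut^{-\delta/2},\qquad t\ge1 .
\]
This completes the proof of \eqref{rates}. Since $f$ is bounded in $H^2$, we also have $u_+\in H^2$ and $f(t)\rightharpoonup u_+$ weakly in $H^2$.

\emph{Convergence in $H^2$.} Let $\epsilon>0$. Since $\cN(s_n)\to0$, the bound \eqref{f2} shows that $\|\Delta u+|k|^2u\|_2\to0$ along the times $s_n$. By Lemma~\ref{lem:tight} we can therefore choose $\Lambda\geq 1$ so that
\[
\limsup_{n\to\infty}\|\Delta u(s_n)+g_n\|_2\le\epsilon,\qquad g_n=\chi\Big(\frac x{\Lambda s_n}\Big)|k(s_n)|^2u(s_n).
\]
On the support of the cut-off we have $|k|\les\Lambda^{1/3}$. Also $|\nabla k|^2\le\rho\les1$ everywhere. Thus $g_n$ is bounded in $H^1$. As $|\hat f|=|\hat u|$ and $\epsilon$ is arbitrary, it follows that
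\[
\lim_{M\to\infty}\ \limsup_{n\to\infty}\int_{|\xi|\ge M}|\xi|^4|\hat f(s_n,\xi)|^2\,d\xi=0 .
\]
Together with the convergence in $L^2$, this gives $f(s_n)\to u_+$ in $H^2$.

Finally, $T(f(t))=E-P(u(t))\to E$ as $t\to\infty$. Evaluating along $s_n$ shows that $T(u_+)=E$. So $f(t)$ converges weakly to $u_+$, and its norm converges to that of $u_+$, for the equivalent Hilbert norm $(T(\cdot)+\|\cdot\|_2^2)^{1/2}$ on $H^2$. Hence $f(t)\to u_+$ in $H^2$, which is \eqref{scat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
Here $1+\delta=\frac{dp}2\le1$. Suppose that $f(t)\to u_+$ in $L^2$. By Lemma~\ref{lem:osc} with $\lambda=0$, the rescaled function \eqref{decomp} of a free solution with data in $X$ converges in $L^2$. By unitarity and density the same holds for all data in $L^2$, in particular for $u_+$. Therefore the function $W(t)$ associated with $u$ converges in $L^2$ to some $W_\infty$, and $W_\infty\ne0$ by conservation of mass.

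By \eqref{decay}, $\|W(t)\|_{p+2}^{p+2}=t^{dp/2}\|u(t)\|_{p+2}^{p+2}$ is bounded. Hence $W(t)\to W_\infty$ in $L^{p+1}_{\rm loc}$, and $F(W(t))\to F(W_\infty)$ in $L^1_{\rm loc}$. Choose $h\in C_c^\infty(\R^d\setminus\{0\})$ with $(F(W_\infty),ih)=1$. Then
\[
\big(F(w),ih_{[t]}\big)=t^{-dp/2}\big(F(W),ih\big)=t^{-dp/2}(1+o(1)).
\]
Since $h$ vanishes near the origin, \eqref{weights} gives $N_t(h_{[t]})=O(t^{-3/2})$. By \eqref{f3} and \eqref{decay} we have $N_t(w)=O(t^{-dp/2})$. Thus \eqref{polar} yields
\[
\cG_t(w,ih_{[t]})=O\big(t^{-\frac{dp}4-\frac34}\big)=o\big(t^{-dp/2}\big).
\]
Lemma~\ref{lem:Weq} now gives $\frac d{dt}(W(t),h)=t^{-dp/2}(1+o(1))$. As $\frac{dp}2\le1$, it follows that $(W(t),h)\to+\infty$. This contradicts the conservation of mass.
\end{proof}

\end{document}
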